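\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sP}{\mathscr P}
\newcommand{\sS}{\mathscr S}
\newcommand{\sC}{\mathscr C}
\newcommand{\sN}{\mathscr N}
\newcommand{\uh}{{\underline h}}
\newcommand{\ug}{{\underline g}}
\newcommand{\ui}{{\underline i}}
\newcommand{\uw}{{\underline w}}
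\newcommand{\la}{\lambda}
\newcommand{\sts}{\mathsf s}
\newcommand{\stt}{\mathsf t}
\newcommand{\cc}{\mathsf c}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Quiver Hecke and singular Bott--Samelson endomorphism algebras]{Quiver Hecke algebras are singular\\ Bott--Samelson endomorphism algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cyclotomic quiver Hecke algebra of affine type $A$ is isomorphic, as a graded $\ZZ$-algebra, to the endomorphism algebra of an explicit sum of singular Bott--Samelson bimodules in an anti-spherical category. The same holds for the quotient attached to any bound on the number of columns, and we present this quotient by generators and relations. This removes the admissibility hypothesis, the bound $e>h$ and the truncation to regular weights from the theorem of Bowman--Cox--Hazi. We deduce that the graded decomposition numbers are $p$-Kazhdan--Lusztig polynomials for every charge, every block and every field.
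\end{abstract}

\maketitle

\section{Introduction}

Two graded theories describe the modular representations of symmetric groups. One is that of the quiver Hecke (or KLR) algebras \cite{KL1,Rou,BK}. The other is that of the Hecke category and its $p$-Kazhdan--Lusztig polynomials \cite{EW,RW}. Bowman, Cox and Hazi \cite{BCH} connected them by an isomorphism of graded $\ZZ$-algebras, between a subquotient of the cyclotomic quiver Hecke algebra $\cH^\sigma_n$ and an endomorphism algebra of Bott--Samelson objects. Their subquotient is formed in two steps. One first passes to the multipartitions $\sP_\uh(n)$ with at most $h_m$ columns in the $m$th component, where $\uh$ must be \emph{$(\sigma,e)$-admissible}:
\[
h_m\leq\sigma_{m+1}-\sigma_m\quad(0\leq m<\ell-1),\qquad h_{\ell-1}<e+\sigma_0-\sigma_{\ell-1}.
\]
This forces $h=h_0+\dots+h_{\ell-1}$ to be less than $e$. One then truncates by an idempotent which sees only regular weights. The extension to singular blocks is raised as a problem in \cite{BCH}.

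In this paper we remove all of these restrictions. Let $e\geq2$, $\sigma\in\ZZ^\ell$ and $\uh\in\ZZ^\ell_{>0}$ be arbitrary. Let $\mathsf n_i(r)$ be the number of pairs $(c,m)$ with $1\leq c\leq\min(h_m,r)$ and $\sigma_m+c-1\equiv i$ modulo $e$. We define $\cH^\sigma_{n,\uh}$ to be the quotient of the quiver Hecke algebra $\cH_n$ by the coefficients of the negative powers of $u$ in
\begin{equation}\label{intro-rel}
u^{\mathsf n_i(r)}\prod_{s\leq r,\ i_s=i+1}(u-y_s)\prod_{s\leq r,\ i_s=i}(u-y_s)^{-1}\;e_\ui
\end{equation}
for all $r\leq n$, all residues $i$ and all residue sequences $\ui$. The case $r=1$ is the cyclotomic relation. This algebra is unchanged if we permute the components or alter the $\sigma_m$ by multiples of $e$. We may therefore always arrange that $(\sigma,\uh)$ is \emph{aligned}, meaning that
\[
\sigma_0+h_0\leq\sigma_1+h_1\leq\dots\leq\sigma_{\ell-1}+h_{\ell-1}\leq\sigma_0+h_0+e.
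\]
Admissible pairs are aligned. Let $\sN$ be the singular anti-spherical category of type $A_{h_0-1}\times\dots\times A_{h_{\ell-1}-1}\backslash\widehat A_{h-1}$, which is linear over a polynomial ring $\cO$. In Section~\ref{sec:gens} we attach a singular Bott--Samelson bimodule $T_\ui$ to each residue sequence $\ui$.

\begin{thmA}
Let $e\geq2$, $\sigma\in\ZZ^\ell$ and $\uh\in\ZZ_{>0}^\ell$ be arbitrary, written in aligned form. For every $n$ there is an explicit isomorphism of graded $\ZZ$-algebras
\[
\cH^\sigma_{n,\uh}\;\cong\;\ZZ\otimes_\cO\End_\sN\Big(\bigoplus_{\ui\in(\ZZ/e\ZZ)^n}T_\ui\Big).
\]
If $h_m\geq n$ for all $m$, then the left-hand side is the whole cyclotomic quiver Hecke algebra $\cH^\sigma_n$.
\end{thmA}

For admissible $\uh$, the relations \eqref{intro-rel} include the relation imposed in \cite{BCH}, and the regular Bott--Samelson bimodules considered there are among the $T_\ui$ (Remark~\ref{compare}). Each $\la\in\sP_\uh(n)$ determines a coset in the affine symmetric group, and we write $\bar w_\la$ for its longest element.

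\begin{thmB}
Under the isomorphism of Theorem A, singular light leaves give a graded cellular basis of $\cH^\sigma_{n,\uh}$, indexed by pairs of standard tableaux of the same shape $\la\in\sP_\uh(n)$. Over any field $\Bbbk$ of characteristic $p\geq0$, the graded decomposition numbers of the cell modules are anti-spherical $p$-Kazhdan--Lusztig polynomials:
\[
[\Delta_\Bbbk(\la):D_\Bbbk(\mu)]_v={}^pn_{\bar w_\la,\bar w_\mu}(v)
\]
if $\la$ and $\mu$ lie in the same orbit, and zero otherwise.
\end{thmB}

\smallskip\noindent{\bf Symmetric groups.}
For $\ell=1$ and $e=p$ we can combine these theorems with the isomorphism of Brundan--Kleshchev \cite{BK}. The results of \cite{BCH} concern regular partitions with fewer than $p$ columns. We obtain the entire group algebra.

\begin{corA}
For every prime $p$ and all $h\geq n$, the graded algebra $\mathbb F_p\mathfrak S_n$ is the endomorphism algebra, specialised to $\mathbb F_p$, of a sum of singular Bott--Samelson objects of type $A_{h-1}\backslash\widehat A_{h-1}$. Every graded decomposition number $[S^\la:D^\mu]_v$ within a block of $\mathbb F_p\mathfrak S_n$ equals ${}^pn_{\bar w_\la,\bar w_\mu}(v)$.
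\end{corA}

\smallskip\noindent{\bf Weightings and blob algebras.}
Bowman \cite{Bow} constructed a graded cellular structure on $\cH^\sigma_n$ for each integral lift $\sigma\in\ZZ^\ell$ of the charge. Every lift is aligned with $\uh=(N-\sigma_0,\dots,N-\sigma_{\ell-1})$, and we may take $N$ as large as we please.

\begin{corB}
For every charge $\sigma\in\ZZ^\ell$ and every field, all graded decomposition numbers of the $\sigma$-weighted cell modules of $\cH^\sigma_n$ are given by the formula of Theorem B.
\end{corB}

At the other extreme, the choice $\uh=(1^\ell)$ is the setting of the generalised blob algebras \cite{LP}. There Theorems A and B cover the singular blocks as well as the regular ones, and they allow repeated or adjacent charges.

\smallskip\noindent{\bf Earlier work.}
Apart from \cite{BCH}, the closest work is that of Elias--Losev \cite{EL}. They express the ungraded decomposition numbers of cyclotomic Hecke and Schur algebras over algebraically closed fields through $p$-Kazhdan--Lusztig polynomials, singular blocks included, by means of a uniqueness theorem for categorifications of Fock space. In particular the numerical part of Corollary A is known at $v=1$; see also \cite{RW,RW2}. What we add is an isomorphism which is graded, integral and valid for all $(\sigma,\uh)$, together with its kernel and the graded formula for all weightings. Theorem A can be viewed as a graded modular analogue of higher level Schur--Weyl duality \cite{BK2}.

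Several of our tools are borrowed. The action of quiver Hecke algebras on singular Soergel bimodules \cite{Wil} is due to Khovanov--Lauda \cite{KL3} in finite type, and to Mackaay--Thiel \cite{MT} and Elias--Losev \cite{EL} in affine type. We use Abe's bimodule form of the Hecke category \cite{Abe,Abe2}. Light leaves are due to Libedinsky \cite{Lib}; see \cite{EKLP} for singular versions. The localisation of the anti-spherical category is due to Libedinsky--Williamson \cite{LW}, and deformed KLR algebras with seminormal forms to Evseev--Mathas \cite{EM}. We do not treat the Schur algebras which cover $\cH^\sigma_n$, and we compare our cell modules with those in the literature only through their graded characters.

\smallskip\noindent{\bf The structure and ideas of the paper.}
Our map goes in the opposite direction to that of \cite{BCH}. Each step of a path is sent to an induction followed by a restriction, so that the quiver Hecke relations become identities between polynomials. The work lies in proving surjectivity and in finding the kernel.

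Sections 2 and 3 introduce the combinatorics and the two algebras, and Section 4 defines the homomorphism. Section 5 proves that it is surjective, by a Mackey theorem for bimodules whose support lies below a ``ceiling''. Section 6 constructs the light leaves basis. Section 7 computes the kernel by closing up the last strand, which relates the problem for $(\uh,n+1)$ to the problem with one column and one strand fewer. Section 8 treats decomposition numbers.

\section{Alcove geometry and path combinatorics}

\subsection{Multipartitions, residues and tableaux}
We keep the conventions of \cite{BCH}. An $\ell$-multipartition $\la$ is identified with its set of nodes $(r,c,m)$, listing row, column and component, and $\la^{(m)}_c$ is the length of the $c$th \emph{column} of the $m$th component. The \emph{content} of $(r,c,m)$ is $\sigma_m+c-r$, and its \emph{residue} is the content modulo $e$. For nodes of equal residue we write $\beta\lhd\alpha$ if $\beta$ has smaller content, or has equal content and lies in a later component. If $\la=\mu\cup\alpha$, we put
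\[
d(\mu,\la)=\#\{\beta\lhd\alpha\text{ addable to }\la\}-\#\{\beta\lhd\alpha\text{ removable from }\la\}.
\]
Let $\Std(\la)$ be the set of standard tableaux of shape $\la$, and let $\stt\dn$ be the result of deleting the largest entry of $\stt$. The degree $\deg\stt$ is the sum of the numbers $d(\mu,\la)$ over the steps which build $\stt$.

\emph{Until the end of Section 6 we assume that $(\sigma,\uh)$ is aligned and that all $h_m\geq1$.}

\subsection{Alcove geometry}
A \emph{point} is a vector $a\in\ZZ^h$, extended to all indices by $a_{k+h}=a_k+e$. We write $\epsilon_k$ for the unit vectors, with $k$ read modulo $h$. The affine symmetric group $W$ consists of the bijections $w$ of $\ZZ$ with $w(k+h)=w(k)+h$ and $\sum_{k=1}^h(w(k)-k)=0$. It has simple reflections $s_k=(k,k+1)$ if $h\geq2$, and it acts on points by $(wa)_{w(k)}=a_k$.

Each orbit contains a unique weakly increasing point $q$, whose stabiliser $W_q$ is a finite standard parabolic subgroup. We identify the orbit with $W/W_q$. Let $w_a$ and $\bar w_a$ be the shortest and longest elements sending $q$ to $a$. We use the following standard facts.
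\begin{itemize}
\item The length $\len a:=\len w_a$ is the number of \emph{inversions}: pairs $k<l$ with $1\leq k\leq h$ and $a_k>a_l$.
\item The Bruhat order on the orbit is generated by the relations $(k,l)a<a$, for inversions $(k,l)$ of $a$.
\item We have $s_k\bar w_a<\bar w_a$ if and only if $a_k\geq a_{k+1}$.
\end{itemize}
A lower ideal for the Bruhat order is called \emph{closed}.

\begin{lem}\label{convex}
Let $b$ be a weakly increasing point and put $\Sigma_b(a)=\sum_{k=1}^h\max(a_k-b_k,0)$. If $a'\leq a$, then $\Sigma_b(a')\leq\Sigma_b(a)$.
\end{lem}

\begin{proof}
The summand is periodic in $k$. If $k<l$ and $a_k>a_l$, then $(a_l-b_k,a_k-b_l)$ is majorised by $(a_k-b_k,a_l-b_l)$. The function $\max(-,0)$ is convex.
\end{proof}

\subsection{Multipartitions as points}
We number column $c$ of component $m$ by $k=h_0+\dots+h_{m-1}+c$. Let $I$ be the set of $s_k$ for which $k$ and $k+1$ are columns of the same component. A point is \emph{dominant} if $a_k<a_{k+1}$ for all $s_k\in I$. The \emph{ceiling} is the point with $b_k=\sigma_m+h_m-1$; alignment says exactly that $b$ is weakly increasing. A point is \emph{bounded} if $a_k\leq b_k$ for all $k$. By Lemma~\ref{convex}, the bounded points of an orbit form a closed set.

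We identify $\la\in\sP_\uh(n)$ with the point $a_k=\sigma_m+c-1-\la^{(m)}_c$, which is the content of the first node of column $k$ outside $\la$. Let $\rho$ be the point of the empty multipartition. The \emph{size} $\sum_{k=1}^h(\rho_k-a_k)$ is constant on orbits. The set $\sP_\uh(n)$ is precisely the set of bounded dominant points of size $n$, and there are no bounded dominant points of negative size. Standard tableaux are the paths from $\rho$ with steps $-\epsilon_k$ which visit only dominant points.

\begin{lem}\label{degree}
Let $\la=\mu\cup\alpha$ lie in $\sP_\uh(n)$ and have point $a$. Suppose that $\alpha$ lies in column $k$ and has content $t=a_k+1$. Then
\[
d(\mu,\la)=\#\{l\in\ZZ: l>k,\ a_l=t\}-\#\{l\in\ZZ:l>k,\ a_l=t-1\}.
\]
\end{lem}

\begin{proof}
For $1\leq l\leq h$ let $\beta_l$ be the first node of column $l$ outside $\la$, and let $\gamma_l$ be the node above it (in row $0$ if the column is empty). Since $\mu$ is dominant, the later columns of the component of $\alpha$ have $a_l>t$. So the two terms count the $\beta_l\lhd\alpha$ and the $\gamma_l\lhd\alpha$. If adjacent columns $l-1,l$ of a component have equal length, then $\beta_l$ and $\gamma_{l-1}$ have equal content and cancel. What remains is the set of addable and removable nodes, with one discrepancy in each component: we have either included $(0,h_m,m)$ or omitted $(1,h_m+1,m)$. Neither node is $\lhd\,\alpha$, for this would give an $l>k$ with $b_l=t-1$, whereas $b_l\geq b_k\geq t$.
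\end{proof}

\section{The two algebras}

\subsection{Singular Soergel bimodules}
Let $R=\ZZ[x_1,\dots,x_h,\hbar]$, with generators in degree $2$. Put $x_{k+h}=x_k-e\hbar$. The group $W$ acts faithfully by $w(x_k)=x_{w(k)}$ and $w(\hbar)=\hbar$, and the simple roots are the $x_k-x_{k+1}$. Grading shifts are given by $N(k)^d=N^{d+k}$, and $\Hom$ includes maps of all degrees. A finite standard parabolic subgroup $W_J$ is a product of symmetric groups permuting a set of free generators of $R$. So the inclusions between the invariant rings $R^J$ are split, free Frobenius extensions.

Let $R_w$ be $R$, with $f$ acting on the right as $w(f)$. Let $\sC^J$ be the category of graded $(R,R^J)$-bimodules $N$ which are finitely generated and torsion-free over $R$, and for which $\mathrm{Frac}(R)\otimes_RN$ is a direct sum of copies of the $\mathrm{Frac}(R)\otimes_RR_w$. The isotypic components are indexed by $W/W_J$ and are preserved by all bimodule maps. The cosets which occur form the \emph{support} of $N$. For a union of cosets $A$, let $\Gamma_AN$ be the sub-bimodule of elements supported on $A$.

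Put $B_s=R\otimes_{R^s}R(1)$, and let $B_\uw$ be the Bott--Samelson bimodule of a word $\uw$. Let $\sS^J\subset\sC^J$ consist of the summands of sums of shifts of the restrictions of the $B_\uw$.

\begin{lem}\label{ind}
Induction and restriction between the rings $R^J$ preserve the categories $\sS^J$.
\end{lem}

\begin{proof}
It suffices to show that $R\otimes_{R^J}R$ is a summand of a shift of $B_\uw$, where $\uw=(t_1,\dots,t_N)$ is a reduced word for the longest element of $W_J$. Map $f\otimes g$ to $f\otimes1\otimes\dots\otimes1\otimes g$. Map $f_0\otimes\dots\otimes f_N$ to $f_0\partial_{t_1}f_1\cdots\partial_{t_N}f_N\in\End_{R^J}(R)$, where the $\partial_t$ are Demazure operators. The composite is an isomorphism because $\partial_{t_1}\cdots\partial_{t_N}$ is a Frobenius trace.
\end{proof}

In rank two this splitting provides the braid morphisms required by \cite[Assumption 3.2]{Abe}. So the following theorem applies to $R$.

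\begin{thm}[{\cite[Section 3, in particular Theorem 3.17]{Abe}}]\label{abe}
Let $B$ be a Bott--Samelson bimodule and $\uw$ a reduced word for $w$. Every morphism $B\to R_w$ factors through the natural surjection $B_\uw\to R_w(\len w)$. If $w$ is maximal in a closed set $A\subset W$, then $\Gamma_AB/\Gamma_{A\setminus w}B$ is a free left $R$-module, with a basis of images of $1\otimes\dots\otimes1$ under morphisms $B_\uw\to B$.
\end{thm}

\begin{cor}\label{lift}
Let $X,Y\in\sS^J$, and let $A'\subset A\subset W$ be closed unions of cosets of $W_J$. Every morphism $X\to\Gamma_AY/\Gamma_{A'}Y$ lifts to $\Gamma_AY$. If $A\setminus A'=wW_J$, then $\Gamma_AY/\Gamma_{A'}Y$ is a sum of shifts of $R_w$.
\end{cor}

\begin{proof}
For $J=\emptyset$, apply Theorem~\ref{abe}, removing one maximal element at a time. In general we may assume that $Y$ is a restriction of a Bott--Samelson bimodule. Restriction commutes with $\Gamma_A$, so the first claim follows by adjunction and Lemma~\ref{ind}. The quotient in the second claim is filtered by free $R$-modules, and $R^J$ acts on it through $w$.
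\end{proof}

Call a short exact sequence in $\sC^J$ \emph{good} if $\Hom(X,-)$ is exact on it for all $X\in\sS^J$. For closed sets $A''\subset A'\subset A$, the corollary shows that the sequence
\[
0\to\Gamma_{A'}Y/\Gamma_{A''}Y\to\Gamma_AY/\Gamma_{A''}Y\to\Gamma_AY/\Gamma_{A'}Y\to0
\]
is good. Restriction preserves good sequences, by adjunction.

For a weakly increasing point $q$ we write $R^q,\sC^q,\sS^q$ for the objects attached to $W_q$, and we let $\sC$ and $\sS$ be the direct sums of these categories over all $q$. Supports are now sets of points. An object is \emph{bounded} if its support is. For a point $a$, let $R_a$ be the restriction of $R_{w_a}$. Let $B_a$ be the restriction of the Bott--Samelson bimodule of a fixed reduced word for $w_a$. It is supported on $\{\leq a\}$, and we have a surjection
\[
\varpi_a:B_a\to B_a/\Gamma_{<a}B_a=R_a(\len a).
\]

\begin{lem}\label{factor}
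For each point $a$ choose $C_a\in\sS$ whose support lies in $\{\leq a\}$ and contains $a$. Let $X,Y\in\sS$ and let $A$ be closed. Every morphism $X\to R_a$ factors through $C_a$. Every morphism $X\to\Gamma_AY$ is a sum of morphisms which factor through the $C_a$ with $a\in A$.
\end{lem}

\begin{proof}
A shift of $R_a$ is a summand of $C_a/\Gamma_{<a}C_a$, so the first claim follows from Corollary~\ref{lift}. For the second we may assume that $A$ is finite. Let $a\in A$ be maximal. The induced map to $\Gamma_AY/\Gamma_{A\setminus a}Y$ is a sum of maps through $C_a$. Lift the maps out of $C_a$ to $\Gamma_AY$, subtract, and use induction.
\end{proof}

\subsection{The anti-spherical category}
\begin{defn}
Let $\sN$ be the quotient of $\sC$ by the ideal generated by the objects $B_s\otimes_RL$, for $s\in I$ and $L\in\sC$. The \emph{singular anti-spherical category} is the image of $\sS$ in $\sN$.
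\end{defn}

Any morphism $B_s\otimes_RL\to N$ factors through the multiplication map $B_s\otimes_RN\to N$. Hence
\begin{equation}\label{coker}
\Hom_\sN(M,N)=\operatorname{coker}\Big(\bigoplus_{s\in I}\Hom(M,B_s\otimes_RN)\to\Hom(M,N)\Big).
\end{equation}
In particular, on $\sS$ we get the same quotient by using only $L\in\sS$. For regular $q$ this is the anti-spherical category of \cite{RW,LW} in its bimodule form. The simple roots in $I$ act as zero on the left, so $\sN$ is linear over
\[
\cO=R/(x_k-x_{k+1}:s_k\in I)=\ZZ[z_0,\dots,z_{\ell-1},\hbar],
\]
where $z_m$ is the image of the $x_k$ in component $m$. We regard $\ZZ$ as the quotient of $\cO$ by its elements of positive degree. The \emph{deformed content} of a node is $\cc(r,c,m)=z_m+(\sigma_m+c-r)\hbar$.

\begin{lem}\label{asph}
Let $X,Y\in\sS$.
\begin{enumerate}
\item The functor $\Hom_\sN(X,-)$ is right exact on good sequences.
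\item If $a$ is not dominant, then $\Hom_\sN(X,R_a)=0$.
\item If $A$ is closed, then in $\sN$ every morphism $X\to\Gamma_AY$ is a sum of morphisms through the $B_a$ with $a\in A$ dominant.
\item Bounded objects of $\sS$ of negative size are zero in $\sN$, and $\End_\sN(B_\rho)=\cO\cdot\mathrm{id}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{coker}, since $\Hom(X,B_s\otimes_R-)\cong\Hom(B_s\otimes_RX,-)$. If $a$ is not dominant, then $\bar w_a$ has a reduced word starting in $I$. Take $C_a$ to be the restriction of its Bott--Samelson bimodule, which is zero in $\sN$. Take $C_a=B_a$ otherwise. Now Lemma~\ref{factor} gives (2) and (3). For (4), apply (3) to an identity morphism and to morphisms $B_\rho\to\Gamma_{<\rho}B_\rho$. No dominant points occur in either case.
\end{proof}

\subsection{The quiver Hecke algebra and its quotient}
For residues $i,j$ put
\[
P_{ij}(u,u')=\begin{cases}u-u'-\hbar&\text{if }j=i-1,\\(u-u')^{-1}&\text{if }j=i,\\1&\text{otherwise.}\end{cases}
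\]
Put $Q_{ij}(u,u')=P_{ij}(u,u')P_{ji}(u',u)$ for $i\neq j$, and $Q_{ii}=0$. The deformed quiver Hecke algebra $\HH_n$ is the $\cO$-algebra generated by orthogonal idempotents $e_\ui$ summing to $1$, commuting elements $y_1,\dots,y_n$ which commute with the $e_\ui$, and elements $\psi_1,\dots,\psi_{n-1}$. We require that $\psi_re_\ui=e_{s_r\ui}\psi_r$, that $\psi_r$ commutes with $y_s$ for $s\neq r,r+1$ and with $\psi_s$ for $|r-s|>1$, and that
\begin{gather*}
(\psi_ry_{r+1}-y_r\psi_r)e_\ui=(y_{r+1}\psi_r-\psi_ry_r)e_\ui=\delta_{i_r,i_{r+1}}e_\ui,\qquad
\psi_r^2e_\ui=Q_{i_ri_{r+1}}(y_r,y_{r+1})e_\ui,\\
(\psi_r\psi_{r+1}\psi_r-\psi_{r+1}\psi_r\psi_{r+1})e_\ui=\delta_{i_r,i_{r+2}}\frac{Q_{i_ri_{r+1}}(y_{r+2},y_{r+1})-Q_{i_ri_{r+1}}(y_r,y_{r+1})}{y_r-y_{r+2}}e_\ui.
\end{gather*}
The grading is the usual one, and $\cH_n=\ZZ\otimes_\cO\HH_n$ is the algebra of \cite{BK,BCH}. The cyclotomic quotient $\HH_n^\sigma$ is defined by the relations $\prod_{\sigma_m\equiv i_1}(y_1-\cc(1,1,m))e_\ui=0$. Its specialisation $\cH_n^\sigma$ is a free $\ZZ$-module of rank $\ell^nn!$ \cite{Li,KK}.

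For $\ug\in\ZZ^\ell_{\geq0}$ and $0\leq r\leq n$, define a Laurent series in $u^{-1}$ by
\begin{equation}\label{Omega}
\Omega_i^r(u;\ug)\,e_\ui=\prod_{\substack{1\leq c\leq g_m\\ \sigma_m+c-1\equiv i}}(u-\cc(1,c,m))\prod_{\substack{s\leq r\\i_s=i+1}}(u-y_s+\hbar)\prod_{\substack{s\leq r\\i_s=i}}(u-y_s)^{-1}\,e_\ui.
\end{equation}
Write $\uh\wedge r$ for the tuple with entries $\min(h_m,r)$.

\begin{defn}
For $\uh\in\ZZ_{\geq0}^\ell$, let $\cI_n(\uh)\subset\HH_n$ be the ideal generated by the coefficients of negative powers of $u$ in the $\Omega_i^r(u;\uh\wedge r)$, for all $i$ and all $r\leq n$.
\end{defn}

Thus $\cH^\sigma_{n,\uh}=\ZZ\otimes_\cO\HH_n/\cI_n(\uh)$. Taking $r=1$ shows that $\cI_n(\uh)$ contains the cyclotomic relations.

\section{Recasting the quiver Hecke generators as bimodule maps}\label{sec:gens}

\subsection{The step functors}
For a point $a$ put $\xi_k(a)=x_k+a_k\hbar$, which depends only on $k$ modulo $h$. With $k,l$ running over $1,\dots,h$, put
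\[
\chi_i^a(u)=\prod_{a_k\equiv i}(u-\xi_k(a)),\qquad D_k(a)=\prod_{l\neq k,\ a_l\equiv a_k}(\xi_k(a)-\xi_l(a)),\qquad c_i(a)=\deg\chi_i^a.
\]
We have $w(\chi_i^a)=\chi_i^{wa}$, and $R^q$ is generated by $\hbar$ and the coefficients of the $\chi_i^q$.

Suppose that $c_i(q)>0$. Choose $t\equiv i$, let $k\in\ZZ$ be minimal with $q_k=t$, and put $q'=q-\epsilon_k$ and $y=\xi_k(q)$. The point $q'$ is weakly increasing. The ring of invariants of $W_q\cap W_{q'}$ is
\begin{equation}\label{G}
G=R^q[y]/(\chi_i^q(y))=R^{q'}[y]/(\chi_{i-1}^{q'}(y-\hbar)),
\end{equation}
and it is generated by $R^q$ and $R^{q'}$. We define
\[
F_i=(-\otimes_{R^q}G)(c_i(q)-1):\sC^q\to\sC^{q'},\qquad E_i=-\otimes_{R^{q'}}G:\sC^{q'}\to\sC^q.
\]
We set $F_i=0$ on $\sC^q$ if $c_i(q)=0$, and $E_i=0$ on $\sC^{q'}$ if $c_{i-1}(q')=0$. These functors preserve $\sS$ and descend to $\sN$. The $F_i$ preserve bounded objects.

\begin{defn}
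We set $T_\ui=F_{i_n}\cdots F_{i_1}B_\rho$ and $T_n=\bigoplus_\ui T_\ui$.
\end{defn}

\subsection{Functions on walks}
Say that a step $a\to a-\epsilon_k$ with $a_k\equiv i$ has type $F_i$ and that its reverse has type $E_i$. We give both the \emph{label} $\xi_k(a)$. A composite of the functors $E_i,F_i$ on $\sC^q$ is given by tensoring with a ring, which is generated over $R^q$ by one element $y$ for each factor. By \eqref{G} and the Chinese remainder theorem, this ring embeds in the ring of $R$-valued functions on the walks of the corresponding type starting at $q$. Here $R^q$ acts on the left by constants, the $r$th element $y$ is the label of the $r$th step, and the right action is through the polynomials $\chi_i^a$ at the endpoint $a$. All formulas below are $W$-equivariant. They therefore hold for any starting point, and so also inside longer walks.

The Frobenius structures on \eqref{G} give adjunctions in both directions, up to shift, with
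\begin{align}
\eta&:\mathrm{id}\to E_iF_i,&(\eta1)(a,a-\epsilon_k,a')&=\delta_{a,a'}D_k(a-\epsilon_k),\notag\\
\varepsilon&:F_iE_i\to\mathrm{id},&(\varepsilon f)(a)&=\textstyle\sum_kf(a,a+\epsilon_k,a)/D_k(a).\label{adj}
\end{align}
The maps $\eta':\mathrm{id}\to F_iE_i$ and $\varepsilon':E_iF_i\to\mathrm{id}$ are given by the same formulas with $+\epsilon_k$ and $-\epsilon_k$ exchanged. These are the usual trace $f\mapsto\sum_\xi f(\xi)/\chi'(\xi)$ and the Casimir element for the quotient by a monic polynomial $\chi$.

\subsection{The homomorphism}
Define $\psi:F_iF_j\to F_jF_i$ as follows. For a walk $\stt$ with steps of types $F_i,F_j$ and labels $y_1,y_2$, let $s\stt$ be the walk with the two steps interchanged, and put
\begin{equation}\label{psi}
(\psi f)(\stt)=P_{ij}(y_1,y_2)\big(f(s\stt)-\delta_{ij}f(\stt)\big).
\end{equation}
If both steps are in the same direction, then $j=i-1$ and $P_{ij}(y_1,y_2)=0$, and we read the right-hand side as zero. Otherwise $s\stt$ has the same endpoint as $\stt$, and its labels are interchanged. So $\psi$ is a well-defined bimodule map, induced by the operator on polynomials which is given by the same formula.

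These operators on polynomials form the polynomial representation of the quiver Hecke algebra \cite[Section 3.2]{Rou}, so they satisfy its relations. The total shift in $F_jF_i$ is $c_i(q)+c_j(q)-2+\delta_{j,i-1}-\delta_{ij}$. Hence $\psi$ has degree $\delta_{j,i-1}+\delta_{i,j-1}-2\delta_{ij}$, as it should. We obtain a homomorphism of graded $\cO$-algebras
\begin{equation}\label{Psi}
\Psi:\HH_n\to\End_\sN(T_n).
\end{equation}
It sends $e_\ui$ to the projection onto $T_\ui$, $y_r$ to the $r$th element $y$, and $\psi_r$ to \eqref{psi} applied to the steps $r$ and $r+1$.

\subsection{Sideways crossings}
Let $\tau=(E_iF_j\varepsilon)\circ(E_i\psi E_i)\circ(\eta F_jE_i):F_jE_i\to E_iF_j$. The next lemma is the part of the relations of \cite{KL3} that we need. We prove it so as to include $e=2$.

\begin{lem}\label{side}
There is a bimodule map $\tau':E_iF_j\to F_jE_i$ such that $1-\tau\tau'$ is a sum of bimodule maps which factor through shifts of the identity functor. If $i\neq j$, then $\tau\tau'=1$.
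\end{lem}

\begin{proof}
Let $k\neq l$ and $a'=a-\epsilon_l+\epsilon_k$, where $a_l\equiv j$ and $a_k\equiv i-1$. We evaluate $\tau f$ on $(a,a-\epsilon_l,a')$ using \eqref{adj} and \eqref{psi}. The factor $\delta$ in $\eta$ leaves a single term, namely
\[
P_{ij}\big(\xi_k(a)+\hbar,\xi_l(a)\big)\,\frac{D_k(a-\epsilon_l)}{D_k(a)}\;f(a,a+\epsilon_k,a').
\]
The ratio of the $D_k$ is $(\xi_k(a)-\xi_l(a))^{-1}$ if $j=i-1$, it is $\xi_k(a)-\xi_l(a)+\hbar$ if $j=i$, and it is $1$ otherwise. In each case we get $(\tau f)(a,a-\epsilon_l,a')=f(a,a+\epsilon_k,a')$.

The substitution $a\mapsto-a$, $\hbar\mapsto-\hbar$ preserves the $\xi_k(a)$. It exchanges steps of types $F_i$ and $E_{1-i}$, shifting their labels by $\hbar$, and so it identifies the corresponding rings of functions. Applying it to $\tau$ gives a map $\tau'$ with $(\tau'f)(a,a+\epsilon_k,a')=f(a,a-\epsilon_l,a')$ for $k\neq l$.

Thus $1-\tau\tau'$ takes values in the functions supported on closed walks. There are no closed walks if $i\neq j$. If $i=j$, these functions form the sub-bimodule on which the two actions of $R^q$ agree. This is $\Hom(\mathrm{id},E_iF_i)\cong\End(F_i)=G$, which is a direct sum of shifts of $R^q$.
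\end{proof}

\section{Surjectivity}

The functors $E_i$ do not preserve bounded objects. We show that they can be avoided nonetheless. Truncations of $E_i$ also play a part in \cite{EL}.

\begin{prop}\label{mackey}
Let $X,Y\in\sS$ be bounded. Every morphism $\phi:F_iX\to F_jY$ in $\sS$ is a sum of morphisms of the following two kinds:
\begin{enumerate}
\item $F_i(f)\circ y^r$ with $f:X\to Y$, occurring only if $i=j$;
\item $F_j(g)\circ\psi_Z\circ F_i(f)$ with $Z\in\sS$ bounded, $f:X\to F_jZ$ and $g:F_iZ\to Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi^\flat:X\to E_iF_jY$ be adjoint to $\phi$. Call a morphism $X\to E_iF_jY$ \emph{trivial} if it is a sum of morphisms $\kappa_Y\circ f$, with $f:X\to Y$ and $\kappa:\mathrm{id}\to E_iF_j$ a bimodule map. Such a $\kappa$ is adjoint to an element of $G=\sum_rR^qy^r$ if $i=j$, and is zero otherwise. So trivial morphisms are adjoint to sums of morphisms of the first kind.

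Write $\tau'_Y\phi^\flat=F_j(\theta)\circ\eta'_X$, where $\theta:E_jX\to E_iY$. By Lemma~\ref{side},
\begin{equation}\label{modtriv}
\phi^\flat\equiv\tau_Y\circ F_j(\theta)\circ\eta'_X\quad\text{modulo trivial morphisms.}
\end{equation}
Let $\Gamma$ denote the part supported on bounded points. We claim that we may assume that $\theta$ lands in $\Gamma E_iY$.

An unbounded point $d$ in the support of $E_jX$ has exactly one index $k$ modulo $h$ with $d_k>b_k$. The step which reaches $d$ must be $+\epsilon_k$. Hence $d_k\equiv j$, and $y$ acts on the component at $d$ by the scalar $\xi_k(d)$. The same applies to $E_iY$. If $i\neq j$, the two supports therefore have no unbounded point in common, and the claim holds.

Suppose that $i=j$. The quotient $E_iY/\Gamma E_iY$ embeds in the sum of the unbounded components. So the map $E_iX\to E_iY/\Gamma E_iY$ induced by $\theta$ commutes with $y$, and it is a map of $(R,G)$-bimodules. By Corollary~\ref{lift}, applied to the group $W_q\cap W_{q'}$, it lifts to a map of $(R,G)$-bimodules $\theta_0:E_iX\to E_iY$. By \eqref{G}, such a map has the form $\sum_ry^r\circ E_i(f_r)$ with $f_r:X\to Y$. Its contribution to \eqref{modtriv} is $\sum_r(\tau\circ F_i(y^r)\circ\eta')_Y\circ f_r$, which is trivial. Replacing $\theta$ by $\theta-\theta_0$ proves the claim.

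By Lemma~\ref{factor}, $\theta$ is now a sum of composites $E_jX\to Z\xrightarrow{\iota}E_iY$ with $Z\in\sS$ bounded. The right-hand side of \eqref{modtriv} becomes a sum of morphisms $\tau_Y\circ F_j(\iota)\circ f$ with $f:X\to F_jZ$. By the definition of $\tau$ and the naturality of $\psi$, such a morphism is adjoint to $F_j(\varepsilon_Y\circ F_i(\iota))\circ\psi_Z\circ F_i(f)$.
\end{proof}

\begin{prop}\label{generate}
Let $Z\in\sS$ be bounded of size $n\geq0$. Then $\Hom_\sN(T_{n+1},F_jZ)$ is spanned by the morphisms $F_j(f)\circ\Psi(x)$, with $f\in\Hom_\sN(T_n,Z)$ and $x\in\HH_{n+1}$.
\end{prop}

\begin{proof}
We use induction on $n$ and apply Proposition~\ref{mackey} with $X=T_n$ and $Y=Z$. Morphisms of the first kind have the required form. One of the second kind is $F_j(g)\circ\psi_{Z'}\circ F_i(f)$, where $Z'$ is bounded of size $n-1$. If $n=0$ it vanishes, by Lemma~\ref{asph}(4). Otherwise we may assume by induction that $f=F_j(f')\circ\Psi(x)$ with $x\in\HH_n$. Then
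\[
F_j(g)\circ\psi_{Z'}\circ F_iF_j(f')\circ\Psi(x)=F_j\big(g\circ F_i(f')\big)\circ\Psi(\psi_nx).\qedhere
\]
\end{proof}

\begin{thm}\label{onto}
The homomorphism $\Psi$ is surjective.
\end{thm}

\begin{proof}
The case $n=0$ is Lemma~\ref{asph}(4). For the inductive step take $Z=T_n$ in Proposition~\ref{generate}.
\end{proof}

\section{Light leaves and localisation}

\subsection{Singular light leaves}
For $\la\in\sP_\uh(n)$ we define the right $\End_\sN(T_n)$-module
\[
\Delta(\la)=\Hom_\sN\big(T_n,R_\la(\len\la)\big).
\]

\begin{lem}\label{filt}
Let $a$ be a point and $t\equiv i$. Let $k_0<k_1<\cdots$ be the integers $k$ with $a_k=t-1$. Then $E_iR_a$ has a finite filtration $N_0\supset N_1\supset\cdots$ with good sequences
\[
0\to N_{r+1}\to N_r\to R_{a+\epsilon_{k_r}}(-2r)\to0.
\]
\end{lem}

\begin{proof}
We have $a+\epsilon_{k_0}>a+\epsilon_{k_1}>\cdots$ and $E_iR_a=R[y]/\prod_r(y-\xi_{k_r}(a)-\hbar)$. Let $N_r$ be the ideal generated by the product of the first $r$ factors. It is the part supported on $\{\leq a+\epsilon_{k_r}\}$. Take $q,q'$ as in \eqref{G}, with $a$ in the orbit of $q'$, and let $Y$ be the $(R,G)$-bimodule $B_a\otimes_{R^{q'}}G$. Up to shift, $N_r=\Gamma_{A_r}Y/\Gamma_{A'}Y$ for the closed sets $A'=\{w:wq'<a\}$ and $A_r=A'\cup\{w:wq\leq a+\epsilon_{k_r}\}$. So the sequences are good.
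\end{proof}

Let $\la=\mu\cup\alpha$, with $a,k,t$ as in Lemma~\ref{degree} and $i\equiv t$. Let $r$ and $r'$ count the indices $l<k$ and $l>k$, respectively, with $a_l=t-1$. Let $s$ and $s'$ do the same for $a_l=t$. By Lemma~\ref{filt}, $\varpi_\mu$ lifts to a homogeneous morphism $B_\mu\to N_r\subset E_iR_\la$. Its adjoint $F_iB_\mu\to R_\la$ lifts along $\varpi_\la$, by Corollary~\ref{lift}, to a homogeneous morphism
\[
\gamma_{\la\mu}:F_iB_\mu\to B_\la.
\]
We compute its degree. The map $B_\mu\to E_iR_\la$ has degree $\len\mu+2r$, the unshifted counit has degree $-2(r+r')$, and the shift in $F_i$ is $s+s'$. Counting inversions gives $\len\la-\len\mu=s-r'$. Hence
\[
\deg\gamma_{\la\mu}=\len\mu+2r-2(r+r')+(s+s')-\len\la=s'-r'=d(\mu,\la).
\]

\begin{defn}
For $\stt\in\Std(\la)$ we define the \emph{light leaf} $\pi_\stt:T_n\to B_\la$ recursively. It is the identity for $n=0$, and $\pi_\stt=\gamma_{\la\mu}\circ F_i(\pi_{\stt\dn})$ if $\stt\dn$ has shape $\mu$.
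\end{defn}

Thus $\pi_\stt$ has degree $\deg\stt$, and it is supported on the summand given by the residue sequence of $\stt$.

The bimodules $B_a$ and $T_n$ carry perfect symmetric forms of degree zero with values in $R$, built from the Frobenius traces and invariant under both actions. We write $f^*$ for the adjoint of a morphism, so that $F_i(f)^*=F_i(f^*)$. If $Y$ carries such a form, then so does $B_s\otimes_RY$. By \eqref{coker}, the operation $*$ therefore descends to $\sN$. Put $C_{\sts\stt}=\pi_\sts^*\pi_\stt$ for $\sts,\stt\in\Std(\la)$.

\begin{prop}\label{span}
The $\varpi_\la\pi_\stt$ span $\Delta(\la)$ over $\cO$. In $\sN$, any morphism $T_n\to B_\la$ is an $\cO$-linear combination of the $\pi_\stt$ plus a sum of morphisms through $B_\nu$, for dominant $\nu<\la$. The $C_{\sts\stt}$ of shapes $\nu\leq\la$ span all endomorphisms of $T_n$ which factor through $B_\la$, and the set of all $C_{\sts\stt}$ spans $\End_\sN(T_n)$.
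\end{prop}

\begin{proof}
The first claim is clear for $n=0$. For $n>0$ we have $\Hom_\sN(F_iT_{n-1},R_\la)\cong\Hom_\sN(T_{n-1},E_iR_\la)$. By Lemmas~\ref{filt} and \ref{asph}(1), this is spanned by lifts of spanning sets of the spaces $\Hom_\sN(T_{n-1},R_{\la+\epsilon_k})$. These spaces vanish unless $\la+\epsilon_k$ is bounded and dominant, that is, unless it is a multipartition $\mu$. By construction, $\varpi_\la\pi_\stt$ corresponds to a lift of $\varpi_\mu\pi_{\stt\dn}$. So the first claim follows by induction.

The second claim follows from the first and Lemma~\ref{asph}(1),(3), applied to the good sequence with surjection $\varpi_\la$. An endomorphism through $B_\la$ has the form $f^*g$ with $f,g:T_n\to B_\la$, so the third follows by induction on $\la$. The last claim then follows from Lemma~\ref{asph}(3).
\end{proof}

\subsection{Localisation}
Let $K$ be the field of fractions of $\cO$. Let $V_\la$ be the space of $K$-valued functions on $\Std(\la)$. For an operator $\phi$ on $V_\la$ we write $(\phi f)(\sts)=\sum_\stt\phi_{\sts\stt}f(\stt)$.

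\begin{prop}\label{local}
We have $K\otimes_\cO\End_\sN(T_n)\cong\prod_{\la\in\sP_\uh(n)}\End_K(V_\la)$. On $V_\la$ the $e_\ui$ and $y_r$ act diagonally, through the residues and deformed contents of a tableau. The $\psi_r$ act by \eqref{psi}, with $f(s_r\stt)=0$ if $s_r\stt$ is not standard.
\end{prop}

\begin{proof}
We work in $K\otimes_\cO\sN$. If $sa=a$ for some $s\in I$, then $R_a$ is a summand of a shift of $B_s\otimes_RR_a$, and so it is zero. If $a$ is dominant and $s\in I$, then the image of a morphism $R_a\to B_s\otimes_RR_a$ consists of elements $\sum f\otimes g$ with $\sum fs(g)=0$. For these, $\sum fg$ is divisible by the simple root of $s$. So $\End_\sN(R_a)=\cO$ by \eqref{coker}. There are no morphisms between distinct $R_a$.

Composing dots on the strands of $B_\rho$ gives morphisms $R_\rho\to B_\rho\to R_\rho$ whose composite is $\pm\prod(x_k-x_l)$, taken over the inversions $(k,l)$ of $\rho$. No inversion lies within one component, so this product is non-zero in $\cO$. By Lemma~\ref{asph}(4), $B_\rho\cong R_\rho$.

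For dominant $a$ the $\xi_k(a)$ are distinct in $\cO$. Evaluation at the roots of $\chi_i^a$ therefore gives $F_iR_a\cong\bigoplus_{a_k\equiv i}R_{a-\epsilon_k}$. If $a-\epsilon_k$ is not dominant, then it is fixed by an element of $I$, and the summand is zero. By induction, the evaluation maps $\ev_\stt$ at standard tableaux identify $T_n$ with $\bigoplus_\la R_\la^{\oplus\Std(\la)}$. Evaluation at a walk which leaves the dominant points is zero. The formulas now follow from \eqref{psi}.
\end{proof}

\begin{thm}\label{cell}
The $C_{\sts\stt}$, for $\sts,\stt\in\Std(\la)$ and $\la\in\sP_\uh(n)$, form a graded cellular $\cO$-basis of $\End_\sN(T_n)$. The anti-involution is $*$, and the cell ideals are given by closed sets. The cell modules are the $\Delta(\la)$, and $\Delta(\la)e_\ui$ is free of graded rank $\sum v^{\deg\stt}$, summed over the $\stt\in\Std(\la)$ of residue sequence $\ui$.
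\end{thm}

\begin{proof}
By Proposition~\ref{local} and its proof, the spanning sets of Proposition~\ref{span} have the size of a basis over $K$. So they are bases. We have $C_{\sts\stt}^*=C_{\stt\sts}$. The multiplication rule follows by applying Proposition~\ref{span} to $\pi_\stt\circ x$, for $x\in\End_\sN(T_n)$.
\end{proof}

By construction, the cellular form on $\Delta(\la)$ is the intersection form: $\pi_\sts\pi_\stt^*$ is the corresponding scalar, modulo morphisms through lower $B_\nu$.

\section{The kernel}

\subsection{Reformulation}
The formulas of Proposition~\ref{local} do not involve $\uh$. Taking $\uh$ large and aligned, we obtain an $\HH_n$-module $V_\la$ for every multipartition $\la$ of $n$. The restriction of $V_\la$ to $\HH_{n-1}$ is the sum of the $V_\mu$, where $\mu$ is obtained by removing a node.

We now allow any $\uh\in\ZZ^\ell_{\geq0}$. Call a multipartition \emph{allowed} if it has at most $h_m$ columns in component $m$, and \emph{forbidden} otherwise. Let $\cJ_n(\uh)$ be the annihilator of the allowed $V_\la$, and put $\mathbb A_n=\HH_n/\cJ_n(\uh)$. By Theorems~\ref{onto} and \ref{cell}, $\cJ_n(\uh)$ is the kernel of $\Psi$ whenever $\Psi$ is defined. So we must prove that $\cI_n(\uh)=\cJ_n(\uh)$. Both ideals are preserved if we permute the components, or replace $(\sigma_m,z_m)$ by $(\sigma_m+e,z_m-e\hbar)$.

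For $\mu\in\sP_\ug(r)$ let $\chi_i^\mu(u;\ug)=\prod(u-\cc(\beta))$. Here $\beta$ runs over the $i$-nodes which are the first node outside $\mu$ in a column $c\leq g_m$. If the first $r$ entries of $\stt$ have shape $\mu$, then the product \eqref{Omega} telescopes, and $\Omega_i^r(u;\ug)$ acts at $\stt$ by this polynomial. Hence $\cI_n(\uh)\subseteq\cJ_n(\uh)$.

\begin{prop}\label{big}
If $h_m\geq n$ for all $m$, then $\mathbb A_n=\HH_n/\cI_n(\uh)=\HH_n^\sigma$.
\end{prop}

\begin{proof}
We have surjections $\HH_n^\sigma\to\HH_n/\cI_n(\uh)\to\mathbb A_n$. The last algebra is free of rank $\ell^nn!$, by Theorem~\ref{cell}. The first is spanned over $\cO$ by $\ell^nn!$ elements, by the graded Nakayama lemma.
\end{proof}

From now on we regard $\cI_n=\cI_n(\uh)$ and $\cJ_n=\cJ_n(\uh)$ as ideals of $\HH^\sigma_n$. We may realise this algebra as $\End_\sN(T_n)$ for any large aligned $\uh'$.

\begin{lem}\label{corner}
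Let $\phi\in\HH^\sigma_{n+1}$. Suppose that $\phi_{\sts\stt}=0$ whenever $\sts\dn$ and $\stt\dn$ both have allowed shape. Then $\phi$ lies in $L=\cJ_n\HH^\sigma_{n+1}+\HH^\sigma_{n+1}\cJ_n$.
\end{lem}

\begin{proof}
The space $K\otimes L$ is spanned by the matrix units for the pairs $(\sts,\stt)$ such that $\sts\dn$ or $\stt\dn$ has forbidden shape. So it suffices to prove that $\HH^\sigma_{n+1}/L$ is torsion-free. This will follow if $C_{\sts\stt}\in L$ for all such pairs, since the quotient is then spanned by as many elements as its generic rank.

We may assume that $(\sigma,\uh)$ is aligned. We use the realisation for $\uh'=\uh+(N,\dots,N)$ with $N>n$, and we let $b'$ be its ceiling. Put $b''=b'-N$. In column $c$ of component $m$ we have $\rho_k-b''_k=c-h_m$. So a multipartition $\mu$ is forbidden exactly when $\Sigma_{b''}(\mu)<\Sigma_{b''}(\rho)$. By Lemma~\ref{convex}, no allowed $\nu$ lies below a forbidden $\mu$, and so $\Hom(R_\nu,B_\mu)=0$. Hence every endomorphism of $T_n$ which factors through a forbidden $B_\mu$ lies in $\cJ_n$.

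Suppose that $\sts\dn$ has forbidden shape $\mu$. Then $C_{\sts\stt}=F_i(\pi_{\sts\dn}^*)\circ g$ for some $g:T_{n+1}\to F_iB_\mu$. By Proposition~\ref{generate}, $C_{\sts\stt}$ is a sum of elements $F_i(\pi^*_{\sts\dn}f)\,x$, with $f:T_n\to B_\mu$ and $x\in\HH^\sigma_{n+1}$. These lie in $\cJ_n\HH^\sigma_{n+1}$, and their adjoints lie in $\HH^\sigma_{n+1}\cJ_n$.
\end{proof}

\subsection{Closing up the last strand}
Fix a residue $i$. Let $\mathsf e_i$ be the sum of the $e_\ui$ with last entry $i$. For a multipartition $\mu$ put
\[
\Theta^\mu(u)=\prod_{\text{removable $i$-nodes }\gamma}(u-\cc(\gamma))\Big/\prod_{\text{addable $i$-nodes }\beta}(u-\cc(\beta)).
\]
Cancelling adjacent columns of equal length gives, for $\mu\in\sP_\ug(n)$,
\begin{equation}\label{Theta}
\Theta^\mu(u)=\chi^\mu_{i-1}(u-\hbar;\ug)\big/\chi_i^\mu(u;\ug+(1,\dots,1)).
\end{equation}
For $\phi\in\HH^\sigma_{n+1}$ and a node $\beta$ addable to $\mu$, let $\phi^{\mu,\beta}\in\End_K(V_\mu)$ be the block of $\phi$ on the tableaux of shape $\mu\cup\beta$ with $n+1$ in $\beta$. If $\beta$ is not addable, we set $\phi^{\mu,\beta}=0$.

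\begin{lem}\label{trace}
There is a map $\tr:\mathsf e_i\HH^\sigma_{n+1}\mathsf e_i\to\HH_n^\sigma$ such that $\tr\phi$ acts on $V_\mu$ as
\[
\sum_{\text{addable $i$-nodes }\beta}\phi^{\mu,\beta}\operatorname{Res}_{u=\cc(\beta)}\Theta^\mu(u).
\]
\end{lem}

\begin{proof}
Use the realisation with $\uh'$ large and all $\sigma_m+h'_m$ equal to one integer which is not congruent to $i$. Put $\tr\phi=\varepsilon'\circ E_i(\phi)\circ\eta$. By \eqref{adj}, this construction sends an endomorphism $f(y)$ of $F_iR_a$ to $\sum_{a_k\equiv i}f(\xi_k(a))D_k(a-\epsilon_k)/D_k(a)$. The coefficient of $f(\xi_k(a))$ is the residue of $\chi^a_{i-1}(u-\hbar)/\chi_i^a(u)$ at $\xi_k(a)$. By \eqref{Theta} and the choice of $\uh'$, this rational function has image $\Theta^\mu$ for $a=\mu$. Now use naturality and the decomposition of $T_n$ in Proposition~\ref{local}.
\end{proof}

Let $M=\{m:\sigma_m+h_m\equiv i\}$. For $m\in M$ put $\alpha_m=(1,h_m+1,m)$ and $\zeta_m=\cc(\alpha_m)$. Put
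\[
\omega(u)=\prod_{m\in M}(u-\zeta_m),\qquad\Lambda_n=\mathbb A_n[u]/(\omega).
\]
An element $\theta\in\Lambda_n$ is determined by the operators $\theta(\zeta_m)$ on the allowed $V_\mu$. For $\phi\in\mathsf e_i\cJ_{n+1}\mathsf e_i$ define
\[
\theta_\phi=\tr\Big(\phi\,\frac{\omega(u)-\omega(y_{n+1})}{u-y_{n+1}}\Big)\in\Lambda_n.
\]
If $\mu$ is allowed, then $\phi^{\mu,\beta}=0$ unless $\beta$ is one of the $\alpha_m$. So Lemma~\ref{trace} gives
\begin{equation}\label{value}
\theta_\phi(\zeta_m)=(\omega\Theta^\mu)(\zeta_m)\;\phi^{\mu,\alpha_m}\quad\text{on }V_\mu.
\end{equation}
The scalar $(\omega\Theta^\mu)(\zeta_m)$ is non-zero exactly when $\alpha_m$ is addable to $\mu$. It follows that $\theta_\phi$ lies in the ideal
\[
\mathcal K_n=\{\theta\in\Lambda_n:\theta(\zeta_m)V_\mu=0\text{ whenever $\mu$ is allowed and $\alpha_m$ is not addable to }\mu\}.
\]
It also follows that the $\theta_\phi$ with $\phi\in\mathsf e_i\cI_{n+1}\mathsf e_i$ form a two-sided ideal $\mathcal K'_n\subseteq\mathcal K_n$ of $\Lambda_n$.

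\begin{lem}\label{gens}
For $0\leq r\leq n$, the ideal $\mathcal K'_n$ contains
\[
\theta_r=\Omega^r_{i-1}(u-\hbar;\uh\wedge r)\prod_{m\in M,\ h_m>r}(u-\zeta_m).
\]
\end{lem}

\begin{proof}
Suppose first that $r=n$. Let $\phi$ be the coefficient of $u^{-1}$ in $\Omega_i^{n+1}(u;\uh\wedge(n+1))\mathsf e_i$. If $\mu$ is allowed and $\alpha_m$ is addable, then $\phi^{\mu,\alpha_m}$ is the scalar $\chi_i^\mu(\zeta_m;\uh\wedge(n+1))$. Apply \eqref{Theta} with $\ug=\uh\wedge n$. Its denominator is $\chi_i^\mu(u;\uh\wedge(n+1))\prod_{m\in M,\,h_m\leq n}(u-\zeta_m)$. Hence $\theta_n$ acts on $V_\mu$ as $\omega(u)\Theta^\mu(u)\chi_i^\mu(u;\uh\wedge(n+1))$. By \eqref{value}, $\theta_\phi=\theta_n$.

Now let $r<n$. By induction on $n$ we have $\theta_r=\theta_{\phi'}$ in $\Lambda_{n-1}$, for some $\phi'\in\mathsf e_i\cI_n\mathsf e_i$. Fix a residue $j$. Let $\phi\in\cI_{n+1}$ be the part of $\psi_n\phi'\psi_n$ with last two residues $(j,i)$. We claim that $\theta_\phi=\pm\theta_{\phi'}\mathsf e_j$ in $\Lambda_n$. Summing over $j$ with these signs then proves the lemma.

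Let $\mu$ be allowed, and let $\sts,\stt$ have shape $\mu\cup\alpha_m$ with $n+1$ in $\alpha_m$. Since $\phi'$ kills the allowed shapes, the only possible contribution to $\phi_{\sts\stt}$ passes through $s_n\sts$ and $s_n\stt$. It requires that $n$ lies in the same $j$-node $\beta$ of $\sts$ and $\stt$, and that $\alpha_m$ is addable to $\nu=\mu\setminus\beta$. So $\phi^{\mu,\alpha_m}$ is block diagonal for the restriction of $V_\mu$. By \eqref{psi}, its block on $V_\nu$ is
\[
P_{ji}(\cc(\beta),\zeta_m)\,P_{ij}(\zeta_m,\cc(\beta))\;(\phi')^{\nu,\alpha_m}
\]
if $\alpha_m$ is addable to $\nu$, and zero otherwise. On the other hand, \eqref{Theta} gives
\[
\Theta^\nu(u)=\pm P_{ji}(\cc(\beta),u)\,P_{ij}(u,\cc(\beta))\,\Theta^\mu(u),
\]
with a sign depending only on $i$ and $j$. The claim follows from \eqref{value}.
\end{proof}

\subsection{The isomorphism}
\begin{thm}\label{kernel}
We have $\cI_n(\uh)=\cJ_n(\uh)$ for all $n\geq0$ and all $\uh\in\ZZ^\ell_{\geq0}$.
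\end{thm}

\begin{proof}
Both ideals are zero for $n=0$. Assume that the theorem holds for $n$ and all $\uh$.

\smallskip\noindent{\bf Step 1.} We show that $\mathcal K_n=\mathcal K'_n$ for each residue $i$. List the $m\in M$ with $h_m\geq1$ as $m_1,\dots,m_k$, in order of weakly decreasing $h_m$. Put $\omega_l=(u-\zeta_{m_1})\cdots(u-\zeta_{m_l})$. Then $\omega_0=1$ and $\omega_k=\theta_0\in\mathcal K'_n$. So it suffices to prove that $\mathcal K_n\cap\omega_{l-1}\Lambda_n\subseteq\mathcal K'_n+\omega_l\Lambda_n$ for each $l$.

Let $\omega_{l-1}\vartheta\in\mathcal K_n$ and $m=m_l$. Let $\uh^-$ be obtained from $\uh$ by lowering $h_m$ by one. The allowed shapes to which $\alpha_m$ is not addable are those in $\sP_{\uh^-}(n)$. So $\vartheta(\zeta_m)$ lies in the image of $\cJ_n(\uh^-)=\cI_n(\uh^-)$ in $\mathbb A_n$. The series which define $\cI_n(\uh^-)$ are those for $\uh$, except that $\Omega^r_{i-1}(u;\uh\wedge r)$ is divided by $u-\zeta_m+\hbar$ when $r\geq h_m$. That image is therefore generated by the elements
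\[
\Omega^r_{i-1}(\zeta_m-\hbar;\uh\wedge r),\qquad h_m\leq r\leq n.
\]
For these $r$, our ordering ensures that $\omega_{l-1}\Omega^r_{i-1}(u-\hbar;\uh\wedge r)$ is a multiple of $\theta_r$. Since $u\equiv\zeta_m$ modulo $u-\zeta_m$, Lemma~\ref{gens} gives $\omega_{l-1}\vartheta\in\mathcal K'_n+\omega_l\Lambda_n$.

\smallskip\noindent{\bf Step 2.} Let $\phi\in\cJ_{n+1}$. Suppose that $\phi_{\sts\stt}\neq0$, and that $\sts\dn$ and $\stt\dn$ have allowed shapes. The common shape of $\sts$ and $\stt$ is forbidden, so $n+1$ lies in the same node $(1,h_m+1,m)$ of both. Thus $\phi_{\sts\stt}$ is an entry of one of the blocks $\phi^{\mu,\alpha_m}$, for some residue $i$.

By Step 1, for each $i$ there is a $\phi_i\in\mathsf e_i\cI_{n+1}\mathsf e_i$ with $\theta_{\phi_i}=\theta_{\mathsf e_i\phi\mathsf e_i}$. By \eqref{value}, all these blocks of $\phi-\sum_i\phi_i$ vanish. By Lemma~\ref{corner}, this difference lies in the ideal generated by $\cJ_n=\cI_n$. Hence $\phi\in\cI_{n+1}$.
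\end{proof}

\begin{thm}
For aligned $(\sigma,\uh)$ with all $h_m\geq1$, the map $\Psi$ induces an isomorphism of graded $\cO$-algebras $\HH_n/\cI_n(\uh)\cong\End_\sN(T_n)$. In particular, Theorem A holds.
\end{thm}

\begin{proof}
Combine Theorems~\ref{onto} and \ref{kernel} with Proposition~\ref{big}, and apply $\ZZ\otimes_\cO-$.
\end{proof}

\section{Decomposition numbers of cyclotomic Hecke algebras}

We return to aligned $(\sigma,\uh)$ with all $h_m\geq1$. Put $\Delta_\Bbbk(\la)=\Bbbk\otimes_\cO\Delta(\la)$, and let $D_\Bbbk(\la)$ be its quotient by the radical of the cellular form. The non-zero $D_\Bbbk(\mu)$ are the simple modules, up to shift \cite{HM}. Each occurs once in $\Delta_\Bbbk(\mu)$, and otherwise only in the $\Delta_\Bbbk(\la)$ with $\la<\mu$. Cellular algebras are split, so we may take $\Bbbk$ to be a prime field.

\subsection{The $p$-Kazhdan--Lusztig polynomials}
Extend scalars to $\mathbb K=\ZZ_p$, or to $\mathbb K=\mathbb Q$ if $p=0$. By \cite{Abe}, the category of regular Soergel bimodules over $\mathbb K$ is Krull--Schmidt and is equivalent to the Hecke category of \cite{EW}. Its indecomposable objects $\mathbf B_y$ are indexed by $y\in W$, and $y$ is the largest element of the support of $\mathbf B_y$. Let $x,y$ be minimal in their cosets $W_Ix$ and $W_Iy$. The anti-spherical $p$-Kazhdan--Lusztig polynomial ${}^pn_{x,y}(v)$ is the graded rank of the space of anti-spherical morphisms from $\mathbf B_y$ to $B_{\underline x}$, modulo lower terms \cite{RW,LW,BCH}. It vanishes unless $x\leq y$, and ${}^pn_{y,y}=1$. By Corollary~\ref{lift} and Lemma~\ref{asph}, this space is $\Hom_\sN(\mathbf B_y,R_x(\len x))$.

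\begin{proof}[Proof of Theorem B]
The cellular basis is that of Theorem~\ref{cell}. Decompose $\mathbb K\otimes T_n$ into indecomposable summands. Let $X$ be one of them, lying over the point $q$. The ring $\End(X\otimes_{R^q}R)=\End(X)\otimes_{R^q}R$ is graded local, since its reduction modulo the graded maximal ideal of $\mathbb K\otimes R$ is a quotient of $\End(X)$. So $X\otimes_{R^q}R$ is a shift of some $\mathbf B_y$. Its support is stable under $W_q$, and so $y=\bar w_\mu$ for a bounded point $\mu$.

If $\mu$ is not dominant, then $\mathbf B_y$ is zero in $\sN$. Hence so is $X$, which is a summand of the restriction of $\mathbf B_y$. Suppose that $\mu$ is dominant, and let $\mathsf f_X$ be the projection onto $X$. For $\la$ in the orbit of $q$, adjunction gives
\[
\Hom_\sN(X,R_\la)\cong\Hom_\sN(X\otimes_{R^q}R,R_{\bar w_\la}).
\]
The difference $\len\bar w_\la-\len\la$ is constant on the orbit. So $\Delta_\Bbbk(\la)\mathsf f_X$ has graded dimension $v^k\,{}^pn_{\bar w_\la,\bar w_\mu}(v)$, with $k$ independent of $\la$. It is zero for $\la$ in any other orbit.

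The image of $\mathsf f_X$ in $\Bbbk\otimes\cH^\sigma_{n,\uh}$ is therefore non-zero. It is primitive, because a non-zero quotient of a graded local ring is graded local. So these graded dimensions are the graded multiplicities of a single simple module. By unitriangularity this module is a shift of $D_\Bbbk(\mu)$, and the shift is fixed by taking $\la=\mu$. Every simple module arises in this way, since the $\mathsf f_X$ sum to the identity.
\end{proof}

\begin{proof}[Proof of Corollaries A and B]
Take $\uh$ large, so that $\cH^\sigma_{n,\uh}=\cH^\sigma_n$. The Specht modules of \cite{BKW} in level one, and the $\sigma$-weighted cell modules of \cite{Bow} in general, have homogeneous bases indexed by standard tableaux, with the residues and degrees of Section 2.1. So they have the same graded characters as the $\Delta_\Bbbk(\la)$. The graded characters of the simple modules are linearly independent (\cite[Theorem 3.17]{KL1} and \cite{KL2}). Hence the graded composition multiplicities agree, where each simple module is labelled by the largest $\mu$ whose cell module contains it.

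For $\ell=1$ this is the usual label. Indeed, if $\la\leq\mu$, then Lemma~\ref{convex}, applied with $b_1=\dots=b_h$ arbitrary, shows that the point $\la$ is majorised by the point $\mu$. This says that $\la$ dominates $\mu$. Finally, $\mathbb F_p\mathfrak S_n\cong\mathbb F_p\otimes\cH_n^{(0)}$ for $e=p$, by \cite{BK}.
\end{proof}

\subsection{The admissible case}
The proof of Theorem B shows that $D_\Bbbk(\mu)\neq0$ exactly when $\mathbb K\otimes T_n$ has an indecomposable summand whose support has largest element $\mu$. In general this holds only for some $\mu$. In the setting of \cite{BCH} it holds for all of them, singular or not.

\begin{prop}
If $\uh$ is admissible, then $D_\Bbbk(\la)\neq0$ for all $\la\in\sP_\uh(n)$. Hence $\Bbbk\otimes\cH^\sigma_{n,\uh}$ is quasi-hereditary.
\end{prop}

\begin{proof}
We show by induction on $n$ that $\la$ is the largest point in the support of some $T_\ui$. Admissibility says that $\rho_1<\dots<\rho_h\leq\rho_{h+1}-2$. Let $a$ be the point of $\la$, and let $k\leq h$ be the last column of maximal length. Then $a_l\geq a_k+2$ for all integers $l>k$. So $\mu=\la+\epsilon_k$ is a multipartition, and $k$ is the largest index at which $\mu$ takes the value $a_k+1$. Let $i\equiv a_k+1$, let $q$ be the weakly increasing point in the orbit of $\mu$, and take $q'$ as in \eqref{G}. Since $\bar w_\mu$ reverses the order on each fibre of $q$, we have $\bar w_\mu q'=\la$. So if the support of an object has largest point $\mu$, then its image under $F_i$ has support in $\{wq':w\leq\bar w_\mu\}$, with largest point $\la$.
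\end{proof}

\begin{rmk}\label{compare}
Let $\uh$ be admissible, so that $B_\rho=R$. Along an alcove path of \cite{BCH}, the functors $F_i$ are identities, except for a restriction to $R^s$ on stepping onto a wall and an induction on stepping off it. So the corresponding $T_\ui$ is the Bott--Samelson bimodule of the word of the path. The regular endomorphism algebra of \cite{BCH}, in its bimodule form, is thus an idempotent truncation of the right-hand side of Theorem A.

The quotient in \cite{BCH} is taken by an element $\mathsf y_\uh$. Its summands are the relations \eqref{intro-rel} for $r=h_m+1$, $i=i_r$ and $\ui=(\sigma_m,\dots,\sigma_m+h_m,\dots)$. So that quotient surjects onto $\cH^\sigma_{n,\uh}$. The surjection is an isomorphism whenever the former is spanned by $\sum_\la|\Std(\la)|^2$ elements, which is the rank given in \cite{BCHM}. With $\mathsf y_\uh$ as defined in \cite{BCH}, our further relations can be necessary when $h_m=\sigma_{m+1}-\sigma_m$. For example, take $e=5$, $\sigma=(0,1)$, $\uh=(1,1)$ and $n=3$. Then $\mathsf y_\uh=y_2e_{(0,1)}+e_{(1,2)}$ kills the one-dimensional module with residue sequence $(0,1,2)$. This is not the residue sequence of any tableau of shape in $\sP_\uh(3)$, and \eqref{intro-rel} gives $e_{(0,1,2)}=0$.
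\end{rmk}

\end{document}
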